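\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\OO}{\mathcal{O}}
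\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Kb}{\overline{K}}

\title{The automorphism groups of the absolute Galois groups of\\
mixed-characteristic local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $K$ be a finite extension of $\QQ_p$, with absolute Galois group
$G_K$. The profinite group $\Out(G_K)$ is often compared with the mapping class
group of a closed surface. We prove that, unlike a mapping class group, it is
never topologically finitely generated: it surjects onto $\ZZ_p^{\NN}$, and it
has no nontrivial finitely generated closed normal subgroup. We also prove that
every isomorphism between open subgroups of $\Aut(G_K)$ and $\Aut(G_{K'})$ comes
from a unique isomorphism $G_K\to G_{K'}$. Both results hold for all $p$, and
rest on an open image theorem for the action of automorphisms of $G_K$ on the
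additive groups of finite extensions of $K$. For odd $p$, we further determine
all but finitely many of the nonabelian composition factors of $\Out(G_K)$, and
recover from them the ramification index and the residue field of $K$.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic task of \emph{anabelian geometry} is to compare the symmetries of a
field with those of its absolute Galois group. For a \emph{number field} $F$
there is no difference between the two: by the Neukirch--Uchida theorem
\cite[Chap.~XII, \S2]{NSW},
\[
  \Aut(F)\xrightarrow{\ \cong\ }\Out(G_F).
\]
For a \emph{mixed-characteristic local field} $K$, i.e., a finite extension of
$\QQ_p$, the corresponding map is still injective, and Mochizuki \cite{Moc}
identified its image as the group of outer automorphisms that respect the
ramification filtration. In general, however, $\Out(G_K)$ is larger
\cite[Chap.~VII, \S5]{NSW}, and its structure has remained unknown.

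The group $G_K$ is topologically finitely generated, so $\Aut(G_K)$ and
$\Out(G_K)$ are profinite. By Tate duality, $G_K$ resembles the fundamental
group of a closed surface, and Kumpitsch \cite{Kum}, Gropper \cite{Gro} and
Kondo \cite{Kon} have developed the resulting analogy between $\Out(G_K)$ and a
\emph{mapping class group}. The analogy raises two basic questions.
\begin{itemize}
\item A mapping class group is generated by finitely many Dehn twists
\cite{Deh,Lic}. Is $\Out(G_K)$ topologically finitely generated?
\item Mapping class groups and automorphism groups of free groups are rigid:
apart from small cases, their automorphisms are the evident ones \cite{Iva,DF}.
Is there a rigidity theorem of this kind for local fields?
\end{itemize}
In this paper, we answer the first question in the negative, and the second in
the affirmative for $\Aut(G_K)$, for every $K$.

\subsection*{Main results}

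We first recall what is known. Through local class field theory and the
$p$-adic logarithm, each $\alpha\in\Aut(G_K)$ induces a $\QQ_p$-linear
automorphism $\alpha_+$ of the algebraic closure $\Kb$ (see \S\ref{s:prelim}).
It preserves $K$ and the trace map $K\to\QQ_p$.

\begin{theorem}[Hoshi--Nishio \cite{HN}, Nishio \cite{Nis}]\label{t:known}
Assume that $p$ is odd and $K\neq\QQ_p$, or that $p=2$ and $\sqrt{-1}\in K$.
Then $\alpha_+|_K$ is unipotent and nontrivial for some $\alpha\in\Aut(G_K)$.
In particular, $\Out(G_K)$ is infinite.
\end{theorem}

The automorphisms in Theorem~\ref{t:known} are analogues of Dehn twists, read
off from a presentation of $G_K$ such as that of Jannsen--Wingberg \cite{JW}.
Kumpitsch \cite{Kum} and Kondo \cite{Kon} studied larger subgroups coming from
mapping class groups, Gropper \cite{Gro} constructed Dehn twists of the maximal
pro-$p$ quotient of $G_K$, and Nishio \cite{Nis2} considered finite subgroups
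of $\Out(G_K)$. The following theorems concern the whole group. In the first
three, the residue characteristic is arbitrary.

\begin{theorem}\label{t:A}
Let $K$ be a finite extension of $\QQ_p$.
\begin{enumerate}
\item[(1)] There is a continuous surjection $\Out(G_K)\to\ZZ_p^{\NN}$. In
particular, $\Out(G_K)$ is not topologically generated by finitely many
elements, nor by finitely many conjugacy classes.
\item[(2)] A topologically finitely generated closed subgroup of $\Out(G_K)$
whose normalizer is open is trivial.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:B}
Let $K$ and $K'$ be mixed-characteristic local fields, and let
\[
  \Phi\colon\mathcal A\xrightarrow{\ \cong\ }\mathcal A'
\]
be an isomorphism of profinite groups between open subgroups of $\Aut(G_K)$ and
$\Aut(G_{K'})$. Then there is a unique isomorphism
$\alpha\colon G_K\to G_{K'}$ such that
$\Phi(\beta)=\alpha\circ\beta\circ\alpha^{-1}$ for all $\beta\in\mathcal A$.
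In particular, every continuous automorphism of $\Aut(G_K)$ is inner, and
\[
  \Aut(G_K)\cong\Aut(G_{K'})\quad\Longleftrightarrow\quad G_K\cong G_{K'}.
\]
\end{theorem}

Both are deduced from a strengthening of Theorem~\ref{t:known}. For a finite
Galois extension $L/K$, let $A_L\subseteq\Aut(G_K)$ be the open subgroup of
automorphisms that preserve $G_L$ and induce the identity on $\Gal(L/K)$. Put
\[
  S_L=\bigl\{u\in\Aut_{\QQ_p[\Gal(L/K)]}(L)\ :\
  \Tr_{L/\QQ_p}\circ\,u=\Tr_{L/\QQ_p}\bigr\}.
\]

\begin{theorem}\label{t:C}
For every finite Galois extension $L/K$, the homomorphism
\[
  \rho_L\colon A_L\to S_L,\qquad\alpha\mapsto\alpha_+|_L
\]
has open image.
\end{theorem}

Theorem~\ref{t:B} recovers $G_K$ from $\Aut(G_K)$. We do not know whether
$\Out(G_K)$ already determines $G_K$. In this direction we prove the following.

\begin{theorem}\label{t:D}
Let $K$ and $K'$ be mixed-characteristic local fields of odd residue
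characteristics. If $\Out(G_K)\cong\Out(G_{K'})$ as profinite groups, then $K$
and $K'$ have isomorphic residue fields and the same absolute ramification
index.
\end{theorem}

No presentation of $G_K$ is used. In \S\ref{s:lift}, we lift automorphisms from
quotients of $G_K$ by means of Tate duality. This is a cohomological form of the
successive approximation used by Labute \cite{Lab} for Demushkin groups and by
Wingberg \cite{Win} for Demushkin formations. Theorem~\ref{t:C} is proved in
\S\ref{s:add}. The representations $\rho_L$ are the counterparts of the actions
on the homology of finite covers studied by Looijenga \cite{Loo} and
Grunewald--Lubotzky \cite{GL}, and their determinants obstruct finite
generation. For free pro-$p$ groups, the failure of finite generation of the
automorphism group is a theorem of Roman'kov \cite{Rom}. In \S\ref{s:modp}, we
describe $\Aut(G_K)$, for odd $p$, in terms of an explicit product of finite
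classical groups. Theorems~\ref{t:A}, \ref{t:B} and \ref{t:D} are proved in
\S\ref{s:proofs}. There we also extend Theorem~\ref{t:A}~(1) to the maximal
$m$-step solvable quotients and to the Demushkin quotient of $G_K$.

\subsection*{Terminology and notation}

\noindent\emph{Groups.}
\begin{itemize}
\item Homomorphisms and cochains of profinite groups are continuous, and
\emph{finitely generated} means topologically finitely generated.
\item $[H,H]$ is the closed commutator subgroup of $H$, and
$H^{\ab}=H/[H,H]$. The maximal pro-$p$ quotient of $H$ is $H(p)$.
\end{itemize}

\noindent\emph{Fields.}
\begin{itemize}
\item $K$ is an extension of $\QQ_p$ of degree $d$, whose residue field has $q$
elements. We write $G=G_K$. Its wild inertia group is $P$, and $T=G/P$.
\item $\mu$ is the group of $p$-power roots of unity in $\Kb$, and
$\chi\colon G\to\ZZ_p^\times$ is the cyclotomic character.
\item For a finite extension $L/K$, the ring of integers is $\OO_L$ and the
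group of principal units is $U^1_L$.
\end{itemize}

\noindent\emph{Modules.}
\begin{itemize}
\item A \emph{simple module} is a finite discrete simple $\FF_p[G]$-module.
\item For a finite module $M$ of $p$-power order, $M^*=\Hom(M,\mu)$.
\end{itemize}

\section{Preliminary notions}\label{s:prelim}

\noindent\emph{Finite generation and duality.}
The group $G$ is prosolvable and finitely generated \cite[(7.4.1)]{NSW}. Hence
$\Aut(G)$ is profinite, and every surjective endomorphism of $G$ is bijective
\cite[\S\S2.5, 4.4]{RZ}. We have the invariant map
$\inv\colon H^2(G,\mu)\xrightarrow{\cong}\QQ_p/\ZZ_p$. By \emph{Tate duality}
\cite[(7.2.6)]{NSW}, for every finite $G$-module $M$ of $p$-power order, the
pairing
\[
  H^i(G,M^*)\times H^{2-i}(G,M)\to\QQ_p/\ZZ_p,\qquad(a,b)\mapsto\inv(a\cup b)
\]
is a perfect pairing of finite groups.

\medskip
\noindent\emph{Simple modules.}
The normal pro-$p$ subgroup $P$ acts trivially on every simple module $M$. The
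group $T$ has a closed normal subgroup $T'$ of order prime to $p$ with
$T/T'\cong\ZZ_p$. Thus $T$ has $p$-cohomological dimension $1$. If
$M\not\cong\FF_p$, then $M^{T'}=0$, so
\begin{equation}\label{e:tame}
  H^1(T,M)=0\qquad(M\not\cong\FF_p).
\end{equation}
Consequently the restriction map $H^1(G,M)\to\Hom_T(P,M)$ is surjective, and it
is bijective if $M\not\cong\FF_p$.

\begin{definition}
Let $R\subseteq P$ be the intersection of the kernels of all $G$-equivariant
homomorphisms from $P$ to simple modules.
\end{definition}

The subgroup $R$ is closed and normal in $G$, and $P/R$ is abelian and killed
by $p$. Since $G$ has a countable base, every closed normal subgroup
$N\subseteq P$ of $G$ has a chain $N=N_0\supseteq N_1\supseteq\cdots$ of closed
normal subgroups of $G$, with trivial intersection, whose successive quotients
are simple modules. We call it a \emph{chief chain} of $N$.

\begin{lemma}\label{l:frattini}
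If $G_0\subseteq G$ is a closed subgroup with $G_0R=G$, then $G_0=G$.
\end{lemma}

\begin{proof}
Otherwise a chief chain of $R$ has consecutive terms $N\supseteq N'$ with
$G_0N=G\neq G_0N'$. The image $C$ of $G_0$ in $G/N'$ meets $M=N/N'$ in a proper
submodule, so $C$ is a complement of $M$. Since $P$ centralizes $M$, we get
$P/N'=M\times(C\cap P/N')$, with both factors normal in $G/N'$. The projection
$P\to M$ is then equivariant and does not kill $N$. This contradicts
$N\subseteq R$.
\end{proof}

\noindent\emph{The additive group.}
Let $L/K$ be finite. The reciprocity map identifies $U^1_L$ with the image of
$P\cap G_L$ in $G_L^{\ab}$, and the logarithm identifies
$U^1_L\otimes_{\ZZ_p}\QQ_p$ with $L$. Under these identifications, transfer maps
become inclusions of fields, conjugation becomes the Galois action, and $\chi$
becomes the inverse of the norm $U^1_L\to\ZZ_p^\times$. Taking the direct limit
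over $L$, one obtains the following known facts. See \cite[\S\S1--2]{Moc} and
\cite[\S3]{Hos}, and \cite[Lemma~2.3]{HN} for the trace.

\begin{proposition}\label{p:plus}
Let $\varphi\colon H\to H'$ be an isomorphism between open subgroups of the
absolute Galois groups of mixed-characteristic local fields $K$ and $K'$.
\begin{enumerate}
\item[(1)] The residue characteristics agree, and $\varphi$ respects the inertia
groups, the wild inertia groups, the Frobenius elements and the cyclotomic
characters.
\item[(2)] $\varphi$ induces a $\QQ_p$-linear bijection
$\varphi_+\colon\Kb\to\overline{K'}$ such that
\begin{equation}\label{e:equiv}
  \varphi_+\circ h=\varphi(h)\circ\varphi_+\qquad(h\in H).
\end{equation}
The construction is compatible with composition and with restriction to open
subgroups. If $\varphi$ is conjugation by $g\in G$, then $\varphi_+=g$.
\item[(3)] If $G_L\subseteq H$ and $\varphi(G_L)=G_{L'}$, then $\varphi_+$
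restricts to the map $L\to L'$ induced by $G_L^{\ab}\to G_{L'}^{\ab}$. This map
commutes with the traces to $\QQ_p$.
\end{enumerate}
\end{proposition}

By \eqref{e:equiv}, $\varphi$ is determined by $\varphi_+$. By (2), $G$ embeds
in $\Aut(G)$, and we identify it with the group of inner automorphisms. By (2)
and (3), the map $\rho_L\colon A_L\to S_L$ is well defined and continuous.

\medskip
\noindent\emph{Isotypic components.}
Let $\Omega$ be an algebraic closure of $\QQ_p$, used as a field of
coefficients, on which $G$ acts trivially. Let $\Irr(G)$ be the set of classes
of irreducible representations of $G$ over $\Omega$ with open kernel. We have
the isotypic decomposition
\[
  \Kb\otimes_{\QQ_p}\Omega=\bigoplus_{V\in\Irr(G)}\Kb_V.
\]
For $L/K$ finite Galois, $L\otimes\Omega$ is the sum of the $\Kb_V$ for which
$V$ factors through $\Gal(L/K)$. By the normal basis theorem, each $\Kb_V$ is
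nonzero and finite-dimensional. For $\alpha\in\Aut(G)$, put
$\alpha V=V\circ\alpha^{-1}$. Then $\alpha_+(\Kb_V)=\Kb_{\alpha V}$ by
\eqref{e:equiv}.

\section{Lifting of automorphisms}\label{s:lift}

Throughout this section, $N$ is a closed normal subgroup of $G$ contained in
$R\cap\Ker\chi$. We write $Q=G/N$, and $\pi\colon G\to Q$ for the projection.
The character $\chi$ factors through $Q$, so $\mu$ is a $Q$-module. A
homomorphism $f\colon G\to Q$ with $\chi\circ f=\chi$ defines a homomorphism
\[
  t_f=\inv\circ f^*\colon H^2(Q,\mu)\to\QQ_p/\ZZ_p.
\]

\begin{definition}
We call $f\colon G\to Q$ \emph{admissible} if $f$ is surjective,
$\chi\circ f=\chi$, and $t_f=t_\pi$.
\end{definition}

Let $N'\subseteq N$ be a closed normal subgroup of $G$ such that $M=N/N'$ is a
simple module. Put $Q'=G/N'$ and $P'=P/N'$, and let $\pi'\colon G\to Q'$ be the
projection. A class $x\in H^2(Q',\mu)$ is represented, for all large $n$, by an
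extension of profinite groups
\[
  1\to\mu_{p^n}\to E\to Q'\to1.
\]
Let $\widetilde M\subseteq E$ be the inverse image of $M$. The group
$\mu_{p^n}$ is central in $\widetilde M$, because $N\subseteq\Ker\chi$. After
increasing $n$, each $m\in M$ has a lift $\tilde m$ with $\tilde m^p=1$. This
lift is unique up to $\mu_p$.

\begin{lemma}\label{l:abelian}
The group $\widetilde M$ is abelian.
\end{lemma}

\begin{proof}
The group $Q'$ acts on $\widetilde M$ by conjugation, and $P'$ acts trivially on
$M$ and on $\mu_p$. Hence $g\in P'$ sends $\tilde m$ to $c(g)(m)\,\tilde m$ for
an element $c(g)(m)\in\mu_p$ that does not depend on the choice of $\tilde m$.
This defines an equivariant homomorphism $c$ from $P'$ to the $T$-module of all
maps $M\to\mu_p$. Its restriction to $M$ is the commutator pairing of
$\widetilde M$, so we must show that $c(M)=0$.

For $m_1,m_2\in M$, write $\tilde m_1\tilde m_2=\zeta\,\widetilde{m_1m_2}$. Then
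$\zeta^p=[\tilde m_2,\tilde m_1]^{p(p-1)/2}$, so $\zeta\in\mu_p$ if $p$ is odd,
and $\zeta\in\mu_4$ if $p=2$. It follows that $c(g)$ is a homomorphism, i.e.,
$c(g)\in M^*$, if $p$ is odd or $g$ fixes $\mu_4$. Thus $c(M)\subseteq M^*$, and
$c(P')\cap M^*$ has index at most $2$ in $c(P')$.

Suppose that $c(M)\neq0$. Then $c(M)=M^*$, as $M^*$ is simple. Also
$\dim M\geq2$, as the commutator pairing is alternating. By \eqref{e:tame},
$M^*$ is a direct summand of the $T$-module $c(P')$. We obtain an equivariant
homomorphism $P\to M^*$ that does not kill $N$, contrary to $N\subseteq R$.
\end{proof}

By Lemma~\ref{l:abelian}, there is a group homomorphism
$s\colon M\to\widetilde M$ that splits the projection, and $\widetilde M$ is a
$Q$-module. The cocycle $g\mapsto{}^gs/s$ defines a class
\[
  r(x)\in H^1(Q,M^*),
\]
which depends only on $x$, and is additive in $x$ by compatibility with Baer
sums. If $r(x)=0$, we may take $s$ equivariant. Then $s(M)$ is normal in $E$,
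and the extension $E/s(M)$ shows that $x$ is inflated from $H^2(Q,\mu)$.

\begin{lemma}\label{l:step}
Every admissible $f\colon G\to Q$ lifts to an admissible homomorphism $G\to Q'$.
\end{lemma}

\begin{proof}
We let $G$ act on $M$ through $f$. Let $\epsilon\in H^2(Q,M)$ be the class of
the extension $Q'$. We have $\pi^*\epsilon=0$, since $\pi$ lifts to $\pi'$. For
each $\lambda\in H^0(G,M^*)=\Hom_Q(M,\mu)$, it follows that
\[
  \inv(\lambda\cup f^*\epsilon)=t_f(\lambda_*\epsilon)=t_\pi(\lambda_*\epsilon)=0.
\]
By Tate duality, $f^*\epsilon=0$. Hence $f$ has a lift $f'\colon G\to Q'$. For
each cocycle $z\colon G\to M$, the map $f'_z(g)=z(g)f'(g)$ is another lift. All
these lifts are compatible with $\chi$, and they are surjective by
Lemma~\ref{l:frattini}.

Let $x$, $E$ and $s$ be as above, and choose a continuous map
$\tilde f\colon G\to E$ that lifts $f'$. The class $f'^*x$ is represented by the
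cocycle $\tilde f(g)\tilde f(h)\tilde f(gh)^{-1}$. If we replace $\tilde f(g)$
by $s(z(g))\tilde f(g)$, this cocycle is multiplied by
\[
  s(z(g))\cdot{}^g\bigl(s(z(h))\bigr)\cdot s(z(gh))^{-1}
  =({}^gs/s)\bigl({}^gz(h)\bigr).
\]
Therefore
\begin{equation}\label{e:var}
  t_{f'_z}(x)=t_{f'}(x)+\inv\bigl(f^*r(x)\cup z\bigr).
\end{equation}

The homomorphism $t_{\pi'}-t_{f'}$ vanishes on the classes inflated from $Q$,
because $t_\pi=t_f$. It therefore vanishes on $\Ker r$. Since $f$ is surjective,
$f^*\colon H^1(Q,M^*)\to H^1(G,M^*)$ is injective. Thus $t_{\pi'}-t_{f'}$ is the
composite of $f^*\circ r$ with a homomorphism from a subgroup of $H^1(G,M^*)$ to
$\QQ_p/\ZZ_p$. This homomorphism extends to $H^1(G,M^*)$, and by Tate duality it
has the form $a\mapsto\inv(a\cup z)$ for some cocycle $z$. For this $z$,
\eqref{e:var} gives $t_{f'_z}=t_{\pi'}$.
\end{proof}

\begin{proposition}\label{p:lift}
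Let $\beta$ be an automorphism of $Q$ such that $\chi\circ\beta=\chi$ and
$t_\pi\circ\beta^*=t_\pi$. Then there is an automorphism $\alpha$ of $G$ with
$\pi\circ\alpha=\beta\circ\pi$.
\end{proposition}

In topological language, an automorphism of $Q$ lifts as soon as it fixes the
orientation character and the image of the fundamental class of $G$.

\begin{proof}
The homomorphism $\beta\circ\pi$ is admissible. Applying Lemma~\ref{l:step}
along a chief chain $(N_i)$ of $N$, we get a compatible sequence of surjections
$G\to G/N_i$. Its limit is a surjective endomorphism $\alpha$ of $G$, hence an
automorphism.
\end{proof}

\section{The action on the additive groups}\label{s:add}

\subsection*{Openness of the image}

Fix a finite Galois extension $L/K$, and put $H=G_L$ and $\Gamma=G/H$. Let $L^0$
be the kernel of $\Tr_{L/\QQ_p}$, and let
\[
  \mathfrak s_L=\Hom_{\QQ_p[\Gamma]}(L,L^0)\subseteq\End_{\QQ_p}(L).
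\]
The group $S_L$ is the set of invertible elements of the affine space
$1+\mathfrak s_L$.

\begin{proof}[Proof of Theorem~\ref{t:C}]
We apply \S\ref{s:lift} to $N=R\cap[H,H]$. The normal subgroup $Z=(R\cap H)/N$
of $Q=G/N$ embeds equivariantly in $H^{\ab}$. We identify it with a subgroup of
$U^1_L$. It contains $(U^1_L)^p$, because $P/R$ is killed by $p$. Hence
$Z\otimes_{\ZZ_p}\QQ_p=L$, and $Z$ contains $\exp(p^n\OO_L)$ for some $n\geq2$.
Put
\[
  Y=\exp(p^n\OO_L\cap L^0),\qquad c=\exp(p^n).
\]
Then $Y$ is a closed normal subgroup of $Q$, free of finite rank over $\ZZ_p$,
and $\chi(Y)=1$. The element $c$ is central in $Q$, and $\chi(c)\neq1$. Let
$\mathcal G$ be the group of automorphisms $\beta$ of $Q$ such that
$\beta(g)\in Yg$ for all $g\in Q$. Its elements preserve $\chi$, and its action
on $Z$ gives a homomorphism $\rho\colon\mathcal G\to S_L$.

\medskip
\noindent\emph{The group $\rho(\mathcal G)$ contains a neighborhood of $1$.}
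Extend the logarithm to $L^\times$ by $\log p=0$. Through the reciprocity map it
defines a $G$-equivariant homomorphism $H/N\to L$. This extends to a cocycle
$z\colon Q\to L$: take its corestriction and divide by the order of $\Gamma$.
The image of $z$ is compact. So for all sufficiently small
$\eta\in\mathfrak s_L$, we have $\eta(z(Q))\subseteq p^n\OO_L\cap L^0$ and
$\eta(\OO_L)\subseteq p\OO_L$. For such $\eta$, the formula
\[
  \beta_\eta(g)=\exp\bigl(\eta(z(g))\bigr)\cdot g
\]
defines an endomorphism of $Q$, since $\eta\circ z$ is a cocycle. It is the
identity on $Q/Y$, and acts on $Y$ as the bijection $1+\eta$. Hence
$\beta_\eta\in\mathcal G$, and $\rho(\beta_\eta)=1+\eta$.

\medskip
\noindent\emph{The inflation $H^2(Q/Y,\mu)\to H^2(Q,\mu)$ has finite cokernel.}
By the Hochschild--Serre spectral sequence, it suffices to show that
$H^1(Q/Y,D_1)$ and $H^0(Q/Y,D_2)$ are finite, where
\[
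  D_i=H^i(Y,\mu)=\Hom({\textstyle\bigwedge^i}Y,\mu).
\]
Each $D_i$ is a finite sum of copies of $\QQ_p/\ZZ_p$, on which the central
element $c$ acts by the scalar $\chi(c)$. Both cohomology groups are therefore
killed by $\chi(c)-1$, hence by a power $p^a$ of $p$. The second is then
contained in the finite group $D_2[p^a]$. The first is a quotient of
$H^1(Q/Y,D_1[p^a])$, which is finite because $Q/Y$ is finitely generated.

\medskip
\noindent\emph{Conclusion.}
For $\beta\in\mathcal G$, the homomorphisms $t_\pi\circ\beta^*$ and $t_\pi$
agree on the classes inflated from $Q/Y$. So the $\mathcal G$-orbit of $t_\pi$
is finite, and its stabilizer $\mathcal G_0$ has finite index. By
Proposition~\ref{p:lift}, each $\beta\in\mathcal G_0$ lifts to an automorphism
$\alpha$ of $G$. Since $Y\subseteq H/N$, we have $\alpha\in A_L$, and
$\rho_L(\alpha)=\rho(\beta)$ by Proposition~\ref{p:plus}~(3). Thus finitely many
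cosets of the compact group $\rho_L(A_L)$ cover a neighborhood of $1$ in $S_L$.
One of them has an interior point, so $\rho_L(A_L)$ is open.
\end{proof}

\begin{remark}
It follows that $\rho_L$ maps every open subgroup of $A_L$ onto an open subgroup
of $S_L$. If $K=\QQ_p$, then $S_K$ is trivial, but $S_L$ has dimension
$[L:K]-1$.
\end{remark}

\subsection*{Determinants}

For $V\in\Irr(G)$, let $A_V\subseteq\Aut(G)$ be the stabilizer of $V$. It is an
open subgroup. We define a continuous homomorphism
\[
  \delta_V\colon A_V\to\Omega,\qquad
  \delta_V(\alpha)=\log\det\bigl(\alpha_+\mid\Kb_V\bigr),
\]
whose values lie in a finite extension of $\QQ_p$. For $\beta\in\Aut(G)$ and
$\alpha\in A_{\beta V}$, we have
\begin{equation}\label{e:conj}
  \delta_V(\beta^{-1}\alpha\beta)=\delta_{\beta V}(\alpha).
\end{equation}
If $V$ factors through $\Gal(L/K)$, we write $e_V$ for the projector of
$L\otimes\Omega$ onto $\Kb_V$. It commutes with $\Gal(L/K)$, and it lies in
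$\mathfrak s_L\otimes\Omega$ when $V$ is nontrivial.

\begin{corollary}\label{c:indep}
Let $V_1,\dots,V_r\in\Irr(G)$ be distinct and nontrivial. Then
$\delta_{V_1},\dots,\delta_{V_r}$ are linearly independent over $\Omega$ on every
open subgroup of $\bigcap_iA_{V_i}$.
\end{corollary}

\begin{proof}
Choose $L$ such that all the $V_i$ factor through $\Gal(L/K)$. If
$\sum c_i\delta_{V_i}$ vanishes on an open subgroup, then by Theorem~\ref{t:C}
\[
  \sum_ic_i\log\det\bigl(1+\eta\mid\Kb_{V_i}\bigr)=0
\]
for all small $\eta\in\mathfrak s_L$. Differentiating at $0$, we find that the
linear form $\eta\mapsto\sum c_i\operatorname{tr}(\eta\mid\Kb_{V_i})$ vanishes on
$\mathfrak s_L$, hence on $\mathfrak s_L\otimes\Omega$. Its value at $e_{V_i}$ is
$c_i\dim\Kb_{V_i}$, so $c_i=0$.
\end{proof}

\section{The action on mod $p$ cohomology}\label{s:modp}

In this section, which is needed only for Theorem~\ref{t:D}, we assume that $p$
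is \emph{odd}. Let $\mathcal S$ be a set of representatives of the simple
modules other than $\FF_p$ and $\mu_p$. For $M\in\mathcal S$, let $k_M$ be the
finite field $\End_T(M)$, and put $n_M=\dim_{k_M}M$. The groups $H^0(G,M)$ and
$H^2(G,M)$ vanish, so the Euler characteristic formula \cite[(7.3.1)]{NSW} gives
\[
  \dim_{k_M}H^1(G,M)=d\,n_M.
\]

Let $o$ be an orbit of the involution $M\mapsto M^*$ on $\mathcal S$. We define
\[
  U_o\subseteq\prod_{M\in o}\GL_{k_M}\bigl(H^1(G,M)\bigr)
\]
as the subgroup that preserves the cup products attached to all equivariant
pairings $M\times M'\to\mu_p$ with $M,M'\in o$. By Tate duality, there are two
cases.
\begin{itemize}
\item If $M\not\cong M^*$, then $U_o\cong\GL_{dn_M}(k_M)$.
\item If $M\cong M^*$, then $U_o$ is a full unitary, orthogonal or symplectic
group. Indeed, $M$ has a nondegenerate equivariant pairing that is symmetric or
alternating, and its adjoint defines an automorphism of $k_M$ of order at most
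$2$. The cup product is then the trace of a nondegenerate hermitian or
skew-hermitian form over $k_M$ with respect to this automorphism.
\end{itemize}

Let $A^1\subseteq\Aut(G)$ be the closed normal subgroup of automorphisms that
induce the identity on $T$ and on $H^2(G,\mu_p)$. Every automorphism of $G$
preserves the procyclic inertia subgroup of $T$ and acts trivially on the
quotient by it. Hence $\Aut(G)/A^1$ is solvable.

\begin{proposition}\label{p:classical}
The homomorphism $A^1\to\prod_oU_o$ given by the action on cohomology is
surjective, and its kernel has an open pro-$p$ subgroup.
\end{proposition}

\begin{proof}
\emph{Surjectivity.} The image is closed, so it suffices to show that it
contains each factor $U_o$. Put $N=R\cap\Ker\chi$ and $Q=G/N$. Let $N_1$ be the
intersection of the kernels of the equivariant homomorphisms from $P$ to members
of $o$. Let $N_0$ be the intersection of $P\cap\Ker\chi$ with the kernels of the
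equivariant homomorphisms from $P$ to all other simple modules. Then
$N=N_0\cap N_1$. The $T$-module $P/N_1$ is finite and semisimple with
constituents in $o$, while $P/N_0$ has no quotient in $o$. Hence $N_0N_1=P$, and
$P/N$ is the direct product of the $T$-modules $Y=N_0/N$ and $N_1/N$. The
projection $Q\to T$ splits, as $T$ has $p$-cohomological dimension $1$. So
\[
  Q=Y\rtimes Q_0,\qquad Q_0=(N_1/N)\rtimes T.
\]
For $M\in o$, \eqref{e:tame} gives $H^1(Q_0,M)=0$ and
$H^1(Q,M)=H^1(G,M)=\Hom_T(Y,M)$.

In particular $H^1(Q_0,Y^*)=0$. By the Hochschild--Serre spectral sequence, a
class in $H^2(Q,\mu)$ that restricts to zero on $Y$ is inflated from $Q/Y$. The
group $H^2(Y,\mu)^{Q}$ consists of the equivariant alternating forms
$Y\times Y\to\mu_p$. Since $p$ is odd, each such form is the antisymmetrization
of an equivariant bilinear form. Since $Y$ is semisimple, that bilinear form is
a sum of forms $\langle a(y),b(y')\rangle$, where $a\in\Hom_T(Y,M)$,
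$b\in\Hom_T(Y,M^*)$ and $M\in o$. We conclude that $H^2(Q,\mu)$ is generated by
the classes inflated from $Q/Y$ and the cup products $a\cup b$.

An element $u\in U_o$ is induced by a $T$-automorphism of $Y$. Extend the latter
by the identity of $Q_0$ to an automorphism $\beta$ of $Q$. It preserves $\chi$,
and it preserves $t_\pi$ by the preceding paragraph. Let $\alpha$ be a lift
given by Proposition~\ref{p:lift}. Then $\alpha$ induces $u$, and acts trivially
on $T$ and on $H^1(G,M')$ for all $M'\in\mathcal S\setminus o$. It fixes a
nonzero cup product in $H^2(G,\mu_p)$, so it lies in $A^1$.

\medskip
\noindent\emph{The kernel.} An open subgroup of the kernel also acts trivially
on $H^1(G,\FF_p)$ and $H^1(G,\mu_p)$. It then acts trivially on $\Hom_T(P,M)$
for every simple module $M$, hence on $P/R$. The automorphisms of $G/R$ that are
trivial on $T$ and on $P/R$ form the group of cocycles $T\to P/R$, which is
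killed by $p$. It remains to see that the automorphisms of $G$ that are trivial
on $G/R$ form a pro-$p$ group. Let $\overline G$ be a quotient of $G$ by an open
characteristic subgroup, $\overline R$ the image of $R$, and $g_1,\dots,g_r$
generators of $\overline G$. By Lemma~\ref{l:frattini}, every tuple in
$g_1\overline R\times\dots\times g_r\overline R$ generates $\overline G$. So the
image of our group in $\Aut(\overline G)$ acts freely on this set, whose
cardinality is a power of $p$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

The first part of Theorem~\ref{t:A} is the case $\Pi=G$ of the following.

\begin{theorem}\label{t:Aplus}
Let $\Pi$ be one of the following groups: $G$; the maximal $m$-step solvable
quotient of $G$, where $m\geq2$; or $G(p)$, if $\mu_p\subseteq K$. Then there is
a continuous surjection $\Out(\Pi)\to\ZZ_p^{\NN}$.
\end{theorem}

\begin{proof}
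The character $\chi$ factors through $\Pi$, and every automorphism of $\Pi$
preserves it. For $G$, this is Proposition~\ref{p:plus}. For the solvable
quotients, it holds because $\chi$ can be recovered group-theoretically from the
maximal metabelian quotient of $G$, by a result of Hyeon \cite[\S3]{Hye}. For
$G(p)$, it holds because $G(p)$ is then a Demushkin group with dualizing module
$\mu$ \cite[Chap.~VII, \S5]{NSW}.

Let $L=K(\mu_{p^n})$, and let $\Pi_L$ be the image of $G_L$ in $\Pi$. In each
case $\Pi_L^{\ab}(p)=G_L^{\ab}(p)$. By the above, $\Aut(\Pi)$ acts on this group
and commutes with $\Gal(L/K)$. Let $V$ be a nontrivial character of $\Gal(L/K)$.
The $V$-isotypic part of $\Pi_L^{\ab}(p)\otimes_{\ZZ_p}\Omega$ is $\Kb_V$. Hence
$\delta_V$ is the composite of $\Aut(G)\to\Aut(\Pi)$ with a homomorphism
$\Aut(\Pi)\to\Omega$ defined by the same formula. Inner automorphisms act on
$\Kb_V$ by roots of unity, so this homomorphism factors through $\Out(\Pi)$.

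By Corollary~\ref{c:indep}, we obtain $[L:K]-1$ linearly independent
homomorphisms $\Out(\Pi)\to\Omega$. Taking their coordinates in a $\QQ_p$-basis
and letting $n$ grow, we see that $\Hom(\Out(\Pi),\ZZ_p)$ has infinite rank. A
sequence of independent elements of it maps $\Out(\Pi)$ onto a closed subgroup
of $\ZZ_p^{\NN}$ of infinite rank. This subgroup is a torsion-free abelian
pro-$p$ group with a countable base, so it is isomorphic to $\ZZ_p^{\NN}$
\cite[\S4.3]{RZ}.
\end{proof}

\begin{proposition}\label{p:elastic}
Let $B\subseteq\Aut(G)$ be a finitely generated closed subgroup that is
normalized by an open subgroup $\mathcal A$ of $\Aut(G)$. Then $B\subseteq G$.
\end{proposition}

\begin{proof}
Let $\beta\in B$. By Proposition~\ref{p:inner}, it suffices to show that $\beta$
fixes every element of $\Irr(G)$. Suppose that $W'=\beta W\neq W$ for some $W$.
Both $W$ and $W'$ are nontrivial. Choose a finite Galois extension $L/K$ such
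that they factor through $\Gal(L/K)$. The group $B_0=B\cap A_W$ is open in $B$,
so it is generated by finitely many elements, say $r$.

Take a prime $\ell>r$ that does not divide $[L:K]$, and let $\psi$ run through
the $\ell$ unramified characters of $G$ of order dividing $\ell$. They are fixed
by $\Aut(G)$, by Proposition~\ref{p:plus}~(1). The $2\ell$ representations
$W\otimes\psi$ and $W'\otimes\psi$ are distinct and nontrivial. For
$\alpha\in\mathcal A\cap A_L$, the commutator
$\alpha^{-1}\beta^{-1}\alpha\beta$ lies in $B_0$, and \eqref{e:conj} gives
\[
  \delta_{W\otimes\psi}(\alpha^{-1}\beta^{-1}\alpha\beta)
  =\delta_{W'\otimes\psi}(\alpha)-\delta_{W\otimes\psi}(\alpha).
\]
By Corollary~\ref{c:indep}, the right-hand sides are linearly independent
functions of $\alpha$. Hence the $\delta_{W\otimes\psi}$ restrict to $\ell$
linearly independent homomorphisms $B_0\to\Omega$. A group with $r$ generators
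has at most $r$ such homomorphisms, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Only (2) remains. Since $G$ is finitely generated, the inverse image in
$\Aut(G)$ of a finitely generated closed subgroup of $\Out(G)$ is finitely
generated. Now apply Proposition~\ref{p:elastic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Write $G'=G_{K'}$, $H=\mathcal A\cap G$ and $H'=\mathcal A'\cap G'$. The group
$H$ is open in $G$, hence finitely generated, and it is normal in $\mathcal A$.
Proposition~\ref{p:elastic} gives $\Phi(H)\subseteq H'$. By symmetry, $\Phi$
restricts to an isomorphism $\varphi\colon H\to H'$. For $\beta\in\mathcal A$ and
$h\in H$, we have $\beta h\beta^{-1}=\beta(h)$ in $\Aut(G)$. Applying $\Phi$, we
get $\Phi(\beta)\circ\varphi=\varphi\circ\beta$ on $H$, and therefore
\begin{equation}\label{e:Phi}
  \Phi(\beta)_+=\varphi_+\circ\beta_+\circ\varphi_+^{-1}.
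\end{equation}

\noindent\emph{Uniqueness.} An isomorphism $\alpha$ as in the statement
restricts to $\varphi$ on $H$. Thus $\alpha_+=\varphi_+$, and this determines
$\alpha$.

\medskip
\noindent\emph{Existence.} Let $g'\in G'$, and put
$u=\varphi_+^{-1}\circ g'\circ\varphi_+$. By Proposition~\ref{p:plus}~(2),
$u=\theta_+$ for an isomorphism $\theta$ between open subgroups of $G$. We claim
that $u$ preserves every $\Kb_V$.

Let $L/K$ be a finite Galois extension. Choose finite Galois extensions $F/K$
and $F'/K'$ such that $F$ contains $L$ and $u(L)$, and $F'$ contains
$\varphi_+(L)$. Let $\mathcal B$ be the open subgroup of those
$\beta\in\mathcal A\cap A_F$ for which $\Phi(\beta)\in A_{F'}$. For
$\beta\in\mathcal B$, the map $\Phi(\beta)_+$ commutes with $g'$ on $F'$. By
\eqref{e:Phi}, $\beta_+u=u\beta_+$ on $L$. By Theorem~\ref{t:C}, the elements
$\rho_F(\beta)-1$ with $\beta\in\mathcal B$ span $\mathfrak s_F$. Hence
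$\eta u=u\eta$ on $L\otimes\Omega$ for all $\eta\in\mathfrak s_F\otimes\Omega$.
This applies to the projectors $e_V$ of $F\otimes\Omega$ with $V$ nontrivial. It
then applies to the remaining projector too, since the sum of all of them is
$1$. As $L$ is arbitrary, the claim follows.

By Proposition~\ref{p:inner}, $u$ is the action of an element of $G$. Thus
$\varphi_+^{-1}G'\varphi_+\subseteq G$ as groups of linear automorphisms of
$\Kb$, and equality holds by symmetry. We obtain a group isomorphism
\[
  \alpha\colon G\to G',\qquad g\mapsto\varphi_+\circ g\circ\varphi_+^{-1}.
\]
It extends $\varphi$ by \eqref{e:equiv}, so it is continuous and
$\alpha_+=\varphi_+$. Now \eqref{e:Phi} reads
$\Phi(\beta)_+=(\alpha\beta\alpha^{-1})_+$, whence
$\Phi(\beta)=\alpha\beta\alpha^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:D}]
We recover $d$ and $q$ from $\Out(G)$. For a finite field $k$, let $\nu(m,k)$ be
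the multiplicity of $\PSL_m(k)$ as a composition factor of $\Out(G)$, i.e., the
supremum of its multiplicities in the finite quotients. The groups $G$ and
$\Aut(G)/A^1$ are prosolvable. By Proposition~\ref{p:classical}, the nonabelian
composition factors of $\Out(G)$ are therefore those of $\prod_oU_o$ together
with finitely many others. For $m\geq5$, the simple group $\PSL_m(k)$ determines
$m$ and $k$, and is not a composition factor of a finite unitary, orthogonal or
symplectic group \cite[\S2.9]{KL}. So for all large $m$, $\nu(m,k)$ is the
number of pairs $\{M,M^*\}$ in $\mathcal S$ with
\[
  M\not\cong M^*,\qquad d\,n_M=m,\qquad k_M\cong k.
\]

We estimate this number. Write $q=p^f$. The group $T$ is generated by a
Frobenius lift $\sigma$ and a generator $\tau$ of its inertia subgroup, with
$\sigma\tau\sigma^{-1}=\tau^q$. By Clifford theory, an irreducible
representation of $T$ of dimension $n$ over $\overline{\FF}_p$ is given by two
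data, which can be prescribed freely: the set of eigenvalues
$\{\vartheta,\vartheta^q,\dots,\vartheta^{q^{n-1}}\}$ of $\tau$, where
$\vartheta\neq0$ has degree $n$ over $\FF_q$, and the nonzero scalar $c$ by which
$\sigma^n$ acts. A simple module $M$ with $n_M=n$ corresponds to a Galois orbit
of such representations, and $k_M$ is their field of definition. It is generated
by $c$ and the coefficients of the characteristic polynomial of $\tau$. Hence,
for large $n$,
\begin{equation}\label{e:upper}
  \nu(dn,k)\leq q^n\,|k|.
\end{equation}

Conversely, take $c=1$. There are at least $q^n/2$ choices of $\vartheta$. Each
gives a module $M$ with $k_M\subseteq\FF_q$, and each module arises from at most
$nf$ of them. If $M\cong M^*$, then $\vartheta^{p^j}=w/\vartheta$ for some $j$
with $0\leq j<[\FF_p(\vartheta):\FF_p]$, where $w\in\FF_p^\times$ gives the
action of $\tau$ on $\mu_p$. Then $\vartheta^{p^{2j}}=\vartheta$, so
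$j\leq nf/2$. The number of such $\vartheta$ is at most
$\sum_{j\leq nf/2}(p^j+1)=O(q^{n/2})$. Hence, for large $n$,
\begin{equation}\label{e:lower}
  \sum_{k\subseteq\FF_q}\nu(dn,k)\geq\frac{q^n}{8nf}.
\end{equation}

It follows that a large integer $m$ is divisible by $d$ if and only if
$\nu(m,k)\neq0$ for some $k$. This determines $d$. By \eqref{e:upper} and
\eqref{e:lower},
\[
  q=\sup_k\ \limsup_{n\to\infty}\ \nu(dn,k)^{1/n}.
\]
This determines $q$, hence $f$ and the ramification index $d/f$.
\end{proof}

\appendix

\section{A criterion for an isomorphism to be inner}

Here we prove the criterion used twice in \S\ref{s:proofs}.

\begin{proposition}\label{p:inner}
Let $\theta\colon H\to H'$ be an isomorphism between open subgroups of $G$, and
assume that $\theta_+(\Kb_V)\subseteq\Kb_V$ for all $V\in\Irr(G)$. Then there is
an element $g\in G$ such that $\theta_+=g$, and $\theta$ is conjugation by $g$.
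\end{proposition}

\begin{remark}
For $H=H'=G$, this follows from the theorem of Jarden--Ritter \cite{JR} that an
automorphism of $G$ preserving all open normal subgroups is inner. We need the
case of open subgroups as well, so we give a direct proof.
\end{remark}

\begin{proof}
Let $L/K$ be a finite Galois extension with $U=G_L\subseteq H$. Since
$L\otimes\Omega$ is a finite sum of isotypic components, $\theta_+(L)=L$. By
\eqref{e:equiv}, the fixed field of $\theta(U)$ is $\theta_+(L)$. Thus
$\theta(U)=U$.

Let $\psi\colon U\to\Omega^\times$ be a character of finite order, and choose
$V\in\Irr(G)$ whose restriction to $U$ contains $\psi$. The space $\Kb_V$
contains a nonzero vector on which $U$ acts by $\psi$. Its image under $\theta_+$
is a nonzero vector of $\Kb_V$ on which $U$ acts by $\psi\circ\theta^{-1}$. By
Clifford's theorem, $\psi\circ\theta^{-1}={}^\gamma\psi$ for some
$\gamma\in G/U$.

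Let $X\cong\ZZ_p^r$ be the quotient of $U^{\ab}(p)$ by its torsion, and let
$D\cong(\QQ_p/\ZZ_p)^r$ be its group of characters of finite order. We have just
seen that $D$ is the union of the finitely many subgroups
\[
  D_\gamma=\{\psi\in D:\psi\circ\theta^{-1}={}^\gamma\psi\},\qquad\gamma\in G/U.
\]
The group $D$ has $p^{nr}$ elements killed by $p^n$, while a proper subgroup has
$O(p^{n(r-1)})$. Hence $D_\gamma=D$ for some $\gamma$. Then $\theta$ and $\gamma$
act in the same way on $X$, and so on $L\subseteq X\otimes_{\ZZ_p}\QQ_p$.

The closed sets $\{g\in G:g|_L=\theta_+|_L\}$ are therefore nonempty, and they
decrease as $L$ grows. By compactness they have a common element $g$. Then
$\theta_+=g$, and \eqref{e:equiv} gives $\theta(h)=ghg^{-1}$ for all $h\in H$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Deh} M.~Dehn, \emph{Die Gruppe der Abbildungsklassen}, Acta Math.
\textbf{69} (1938).

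\bibitem{DF} J.~L.~Dyer and E.~Formanek, \emph{The automorphism group of a free
group is complete}, J. London Math. Soc. (2) \textbf{11} (1975).

\bibitem{Gro} N.~Gropper, \emph{Surfaces and $p$-adic fields I: Dehn twists},
arXiv:2303.04309.

\bibitem{GL} F.~Grunewald and A.~Lubotzky, \emph{Linear representations of the
automorphism group of a free group}, Geom. Funct. Anal. \textbf{18} (2009).

\bibitem{Hos} Y.~Hoshi, \emph{Introduction to mono-anabelian geometry}, Publ.
Math. Besan\c{c}on, Alg\`ebre et Th\'eorie des Nombres (2021).

\bibitem{HN} Y.~Hoshi and Y.~Nishio, \emph{On the outer automorphism groups of
the absolute Galois groups of mixed-characteristic local fields}, Res. Number
Theory \textbf{8} (2022).

\bibitem{Hye} S.-H.~Hyeon, \emph{The $m$-step solvable anabelian geometry of
mixed-characteristic local fields}, arXiv:2405.16950.

\bibitem{Iva} N.~V.~Ivanov, \emph{Automorphisms of complexes of curves and of
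Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), no.~14.

\bibitem{JW} U.~Jannsen and K.~Wingberg, \emph{Die Struktur der absoluten
Galoisgruppe $\mathfrak p$-adischer Zahlk\"orper}, Invent. Math. \textbf{70}
(1982).

\bibitem{JR} M.~Jarden and J.~Ritter, \emph{Normal automorphisms of absolute
Galois groups of $\mathfrak p$-adic fields}, Duke Math. J. \textbf{47} (1980).

\bibitem{KL} P.~Kleidman and M.~Liebeck, \emph{The Subgroup Structure of the
Finite Classical Groups}, Cambridge University Press, 1990.

\bibitem{Kon} K.~Kondo, \emph{Anabelian aspects of the outer automorphism groups
of the absolute Galois groups of mixed-characteristic local fields},
arXiv:2512.09231.

\bibitem{Kum} T.~Kumpitsch, \emph{Outer automorphisms of the absolute Galois
group of local fields of mixed characteristic}, thesis, Goethe-Universit\"at
Frankfurt, 2022.

\bibitem{Lab} J.~P.~Labute, \emph{Classification of Demushkin groups}, Canad. J.
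Math. \textbf{19} (1967).

\bibitem{Lic} W.~B.~R.~Lickorish, \emph{A finite set of generators for the
homeotopy group of a $2$-manifold}, Proc. Cambridge Philos. Soc. \textbf{60}
(1964).

\bibitem{Loo} E.~Looijenga, \emph{Prym representations of mapping class groups},
Geom. Dedicata \textbf{64} (1997).

\bibitem{Moc} S.~Mochizuki, \emph{A version of the Grothendieck conjecture for
$p$-adic local fields}, Internat. J. Math. \textbf{8} (1997).

\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of
Number Fields}, 2nd ed., Springer, 2008.

\bibitem{Nis} Y.~Nishio, \emph{On the outer automorphism groups of the absolute
Galois groups of $2$-adic local fields}, arXiv:2512.05095.

\bibitem{Nis2} Y.~Nishio, \emph{Finite subgroups of outer automorphism groups of
the absolute Galois groups of mixed-characteristic local fields},
arXiv:2609.19696.

\bibitem{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite Groups}, 2nd ed.,
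Springer, 2010.

\bibitem{Rom} V.~A.~Roman'kov, \emph{Infinite generation of automorphism groups
of free pro-$p$ groups}, Siberian Math. J. \textbf{34} (1993).

\bibitem{Win} K.~Wingberg, \emph{Der Eindeutigkeitssatz f\"ur
Demu\v{s}kinformationen}, Invent. Math. \textbf{70} (1982).

\end{thebibliography}

\end{document}
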